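\documentclass[11pt,oneside]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DN}{\Lambda}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\hh}{\mathbf h}
\newcommand{\nv}[1]{\lVert #1\rVert_{\vartheta}}

\title{The anisotropic Calder\'on problem for metrics\\ of Sobolev class \(H^s\), \(s>n/2+1\)}
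\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Riemannian metric of class \(H^s\), \(s>n/2+1\), on a compact
manifold of dimension \(n\ge3\) is determined up to isometry by its
Dirichlet-to-Neumann map on any open boundary patch.  This is the whole range
of exponents in which \(H^s\) metrics are Lipschitz.  The curvature may be
unbounded on every open set, and no smallness or structural condition is
imposed.  As in the recent solution of the smooth problem, the proof continues
a mixed Green kernel toward the diagonal.  The curvature bounds of the smooth
theory are replaced by a conformal change, built from a potential of the
\(H^s\) energy, which makes the curvature negative.  The kernel is then
controlled by a Carleman estimate for an ultrahyperbolic operator.
\end{abstract}

\section{Introduction}

Let \((M,g)\) be a compact connected Riemannian manifold with boundary, of
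dimension \(n\ge3\).  In local coordinates, its harmonic functions are the
solutions of the conductivity equation
\begin{equation}
  \diver(\sigma\nabla u)=0,\qquad \sigma=(\det g)^{1/2}g^{-1},
  \label{eq:conductivity}
\end{equation}
and every symmetric positive definite matrix field \(\sigma\) arises in this
way.  The Dirichlet-to-Neumann (DN) map on an open set
\(\Gamma\subset\partial M\) is unchanged by diffeomorphisms that fix
\(\Gamma\).  The anisotropic Calder\'on problem asks whether there is any other
ambiguity.  The answer depends on the regularity of \(g\), and our aim is to
prove uniqueness for metrics with little more than one continuous derivative.

The problem originates in \cite{Calderon}.  For scalar conductivities and full
data, uniqueness was proved in \cite{SU} and later extended to \(C^1\) and
Lipschitz coefficients \cite{HT,CR}.  For a long time, anisotropic results
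required additional structure: real analyticity \cite{LeeU,LaU}, a known
conformal class of product type \cite{DKSU}, or finitely many parameters.
Results of the last kind were obtained for piecewise constant tensors in
\cite{AdHG} and for piecewise polynomial tensors by C\^arstea \cite{Carstea},
whose paper is our starting point.  There the known region is enlarged one
cell at a time, and the polynomial structure carries information from the
faces of a cell to its interior.  Theorem \ref{thm:local} below enlarges the
known region without any such structure.

In 2026, Lin \cite{Lin} proved rigidity near the Euclidean metric, and
Mu\~noz-Thon and Stefanov \cite{MS} proved that a conformally Euclidean metric
is rigid among smooth metrics close to it in \(H^s\), for integer \(s>n/2+1\).
The problem for arbitrary \(C^\infty\) metrics, with data on any patch, was
then solved in a preprint of OpenAI \cite{OA}.  See \cite{CO} for a formal
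verification and \cite{OAconn,CJLT} for connections and potentials.  At the
other end of the scale, uniqueness from partial data fails for H\"older
continuous metrics \cite{DKN}, and uniqueness from full data fails for bounded
measurable conductivities \cite{OAnon}.

We prove global uniqueness for all metrics in \(H^s\), \(s>n/2+1\).  Such a
metric may be no better than \(C^{1,\eps}\) for a small \(\eps>0\), in any
coordinates and on any open set.  For an example, let \(\{x_k\}\) be dense in
the unit ball, let \(1<\alpha<2\), and set
\begin{equation}
  g=e^{2\phi}|dx|^2,\qquad \phi(x)=\sum_k2^{-k}|x-x_k|^\alpha .
\end{equation}
Then \(g\in H^s\) for \(s<n/2+\alpha\), and its scalar curvature is unbounded
on every open set.  We do not know of an earlier global uniqueness theorem for
general metrics with unbounded curvature.  Our result does not cover all
Lipschitz metrics or coefficients with jumps, and we do not claim that
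uniqueness fails for \(s\le n/2+1\).

The outline of the proof is due to \cite{OA}.  From that paper we take the
mixed Green kernel \(K(x,y)\), harmonic for one metric in \(x\) and for the
other in \(y\), and its continuation outside shrinking tubes around the
diagonal.  We also take from it the reproduction of harmonic coordinates, the
bootstrap between the tube radius and the difference of the metrics, and the
passage from local to global uniqueness, which in turn builds on \cite{LLS}.
The finite type of the conformal Killing equation is used in \cite{OAconn}, and
we use its analogue for tensors of every degree.  No theorem from these papers
is assumed here.

The obstacle at low regularity is geometric.  Continuation of \(K\) into a tube
uses convexity of the tube, and this convexity is governed by the sectional
curvature.  Three ingredients overcome the lack of a curvature bound.  First,
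the function \(|x|^\eps\) is strictly subharmonic on every two-plane, in the
sense studied in \cite{HL}.  Convolving it with the \(H^s\) energy density of
the metrics gives a bounded conformal factor whose negative curvature dominates
all their irregularities.  This works when that energy is finite for some
\(s>n/2+1\).  Weights adapted to rough coefficients have a precedent in unique
continuation \cite{KT}.  Second, the tubes are characteristic for
\(\Delta_x-\Delta_y\), and we prove a Carleman estimate for this operator with
a weight vanishing on a tube, in the spirit of the estimates for the wave
equation in \cite{AS}.  It replaces the angular estimate of \cite{OA}.  Third,
there are no spare derivatives with which to interpolate.  We show instead that
the difference of the metrics is concentrated at wavelengths close to the tube
radius, so that its \(H^s\) regularity can be used almost without loss.

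\subsection{Assumptions and notation}

Manifolds are compact, connected and smooth, with nonempty smooth boundary, and
functions are real valued.  An \(H^s\) metric is a positive definite metric
whose coefficients belong to \(H^s\) up to the boundary.  For
\(f,f'\in H^{1/2}(\partial M)\) with compact support in \(\Gamma\), put
\begin{equation}
  \langle\DN_{g,\Gamma}f,f'\rangle=\int_M\langle du_f,du_{f'}\rangle_g\,dV_g ,
\end{equation}
where \(u_f\) is the harmonic extension of \(f\).

In the proofs we lower \(s\), if necessary, so that
\begin{equation}
  s=n/2+1+\eps,\qquad 0<\eps<1/4 .
\end{equation}
Then \(H^s\subset C^{1,\eps}\), and neither \(s\) nor \(s-1/2\) is an integer.
We use the following standard facts freely.  Harmonic functions are of class
\(H^{s+1}\), up to the boundary if their boundary values are smooth.  The class
of \(H^s\) metrics is preserved by \(H^{s+1}\) changes of coordinates.  In
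harmonic coordinates the columns of \(\sigma\) are divergence free, so that
\eqref{eq:conductivity} reads \(\sigma:\nabla^2u=0\) and its solutions are
\(C^{3,\eps}\).  Unique continuation holds for second order elliptic equations
with real \(C^1\) principal coefficients \cite[Chapter VIII]{Hormander}.
Finally, Dirichlet Green functions are symmetric and are \(O(|x-y|^{2-n})\)
\cite{LSW}.

\subsection{Main result}

\begin{theorem}
\label{thm:main}
Let \(n\ge3\) and \(s>n/2+1\).  Let \(g_1,g_2\) be \(H^s\) metrics on
\(n\)-manifolds \(M_1,M_2\) whose boundaries have a nonempty open subset
\(\Gamma\) in common.  If
\[
  \DN_{g_1,\Gamma}=\DN_{g_2,\Gamma},
\]
then there is a bi-Lipschitz homeomorphism \(\Psi:M_1\to M_2\), which is a
diffeomorphism of class \(H^{s+1}_{\mathrm{loc}}\) between the interiors, such
that
\[
  \Psi|_\Gamma=\Id,\qquad g_1=\Psi^*g_2 .
\]
\end{theorem}

\begin{corollary}
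\label{cor:conductivity}
Let \(\Omega\subset\R^n\), \(n\ge3\), be a bounded smooth domain and let
\(\Gamma\subset\partial\Omega\) be nonempty and open.  Let
\(\sigma_1,\sigma_2\in W^{t,q}(\Omega)\) be symmetric and uniformly elliptic,
where \(1<q\le2\) and \(t>1+n/q\).  If their DN maps agree on \(\Gamma\), then
\[
  \sigma_2\circ\Psi=\frac{D\Psi\,\sigma_1\,D\Psi^T}{|\det D\Psi|}
\]
for a bi-Lipschitz homeomorphism \(\Psi\) of \(\overline\Omega\) that fixes
\(\Gamma\) and is a \(C^2\) diffeomorphism of \(\Omega\).
\end{corollary}

\begin{proof}
By Sobolev embedding, \(\sigma_j\in H^s\) for some \(s>n/2+1\).  Apply Theorem
\ref{thm:main} to \(g_j=(\det\sigma_j)^{1/(n-2)}\sigma_j^{-1}\).
\end{proof}

The main work is the following local statement, which is written in harmonic
coordinates.

\begin{theorem}
\label{thm:local}
Let \(n\ge3\) and \(s>n/2+1\).  Let \(\sigma_1,\sigma_2\) be symmetric positive
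definite \(H^s\) matrix fields near \(0\in\R^n\), with \(\diver\sigma_j=0\).
Let \(G_j(x,y)\) be symmetric kernels defined near \((0,0)\), continuous off
the diagonal, such that
\[
  -\diver_x(\sigma_j\nabla_xG_j)=\delta_y,\qquad |G_j(x,y)|\le C|x-y|^{2-n}.
\]
Suppose that \(\sigma_1=\sigma_2\) on \(U\) and \(G_1=G_2\) on \(U\times U\),
where \(U\) is an open ball with \(0\in\partial U\).  Then
\(\sigma_1=\sigma_2\) near \(0\).
\end{theorem}

Section \ref{sec:kernel} constructs the mixed kernel at a fixed distance from
the diagonal.  Section \ref{sec:geometry} builds the conformal metric and
continues the kernel to its tubes.  Section \ref{sec:estimates} contains the
estimates and the proof of Theorem \ref{thm:local}.  Theorem \ref{thm:main} is
deduced in Section \ref{sec:global}, using a boundary determination result
proved in the appendix.

\section{Continuation of the mixed Green kernel}
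\label{sec:kernel}

\subsection{Normalizations}

Throughout Sections \ref{sec:kernel}--\ref{sec:estimates} we are in the setting
of Theorem \ref{thm:local}.  After a linear change of variables,
\(\sigma_j(0)=I\) and \(U\subset\{x_n<0\}\).  For a small \(\delta>0\), replace
\(\sigma_j\), \(G_j\) and \(U\) by \(\sigma_j(\delta x)\),
\(\delta^{n-2}G_j(\delta x,\delta y)\) and \(\delta^{-1}U\).  Put
\begin{equation}
  a=\sigma_1,\qquad a'=\frac{n\,\sigma_2}{\tr(\sigma_1^{-1}\sigma_2)},\qquad
  b=a'-a,\qquad L=a:\nabla^2,\qquad L'=a':\nabla^2,
\end{equation}
and write \(G=G_1\).  The operator \(L\) is formally symmetric, and
\(\tr(a^{-1}b)=0\).  As \(\delta\to0\), both \(a\) and \(a'\) tend to \(I\) in
\(H^s\) on bounded sets, and \(U\) increases to the lower half-space.

Let \(G_0\) be the Euclidean fundamental solution.  On bounded sets,
\begin{equation}
  \sup|x-y|^{n-2+j}\,|\nabla^j(G-G_0)|\longrightarrow0
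  \quad\text{as }\delta\to0,\qquad j\le2 .
  \label{eq:green-limit}
\end{equation}
Indeed, rescale about \(y\) by \(|x-y|\).  By the Schauder estimates, the
rescaled kernels have subsequential limits in \(C^2\) off the diagonal.  Each
limit is a fundamental solution of the Laplacian on \(\R^n\) that decays at
infinity, so it is \(G_0\).

A \emph{bisolution} is an \(H^2_{\mathrm{loc}}\) function satisfying
\(L_xK=L'_yK=0\).  Since \(L_x+L'_y\) is elliptic, bisolutions are
\(C^{3,\eps}\) and have the unique continuation property.  Schauder estimates
in each variable separately show that their derivatives
\(\partial_x^\alpha\partial_y^\beta\), \(|\alpha|,|\beta|\le2\), are
continuous.  The hypotheses give a well defined bisolution
\begin{equation}
  K(x,y)=
  \begin{cases}
    G_1(x,y),&y\in U,\\
    G_2(x,y),&x\in U,
  \end{cases}
  \qquad x\ne y .
  \label{eq:cross}
\end{equation}
We use the same letter for its extensions, and set \(H=K-G\).  Thus
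\begin{equation}
  L_xH=0,\qquad L'_yH=-b(y):\nabla_y^2G,\qquad H=0\ \text{ for }y\in U .
  \label{eq:H}
\end{equation}

\subsection{A Hartogs lemma}

Let \(P\) be a second order elliptic operator with real \(C^{1,\eps}\)
coefficients near the closure of a bounded open set \(X\).  We call
\(\varphi\in C(\overline X)\) a \emph{Carleman weight} for \(P\) if
\[
  \|e^{t\varphi}u\|_{L^2}\le C\|e^{t\varphi}Pu\|_{L^2},
  \qquad u\in H^2_0(X),\quad t\ge t_0 .
\]
Suppose that \(\varphi\) is smooth, that \(d\varphi\ne0\) on \(\overline X\),
and that, for the metric defined by the principal part of \(P\),
\begin{equation}
  \tr_\Pi\nabla^2\varphi>0\quad\text{for every two-plane }\Pi
  \text{ containing }\nabla\varphi .
  \label{eq:hormander}
\end{equation}
Here \(\tr_\Pi\) is the trace of the restriction to \(\Pi\).  This is
H\"ormander's condition, and \cite[Theorem 8.3.1]{Hormander} gives
\begin{equation}
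  t^{3/2}\|e^{t\varphi}u\|+t^{1/2}\|e^{t\varphi}\nabla u\|
  \le C\|e^{t\varphi}Pu\| .
  \label{eq:classical-carleman}
\end{equation}
The constants are uniform under small \(C^1\) changes of the principal
coefficients and bounded changes of the others.

The next lemma adapts Ehrenpreis' proof of the Hartogs theorem
\cite{Ehrenpreis}.  It takes the place of the product continuation in
\cite[Section 3]{OA}.

\begin{lemma}
\label{lem:hartogs}
Let \(\varphi_j\) be a Carleman weight for \(P_j\) on \(X_j\), \(j=1,2\), and
put \(\varphi(x,y)=\varphi_1(x)+\varphi_2(y)\).  Let \(k\) have continuous
derivatives \(\partial_x^\alpha\partial_y^\beta\), \(|\alpha|,|\beta|\le2\), on
\(X_1\times X_2\), and suppose that \(P_1k=P_2k=0\) outside a compact set
\(Z\subset\overline{X_1}\times\overline{X_2}\).  Assume that
\[
  \varphi<c_1\ \text{ on }Z\cap\partial(X_1\times X_2),\qquad
  \varphi\le c_2\ \text{ on }Z,\qquad c_1<c_2 .
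\]
Then there is a solution of \(P_1\widetilde k=P_2\widetilde k=0\) on
\(\{\varphi>c_1\}\) that equals \(k\) on \(\{\varphi>c_2\}\).  Its local
\(L^2\) norms are bounded in terms of the weights, the Carleman constants, and
local bounds for the coefficients and the above derivatives of \(k\).
\end{lemma}

\begin{proof}
Choose \(\chi\in C_c^\infty(X_1\times X_2)\) equal to one near
\(Z\cap\{\varphi\ge c_1\}\), and set \(f_j=\chi P_jk\).  The function
\(f=P_2f_1-P_1f_2\) is supported in \(\{\varphi\le c_1\}\).

Write \(\|u\|_t=\|e^{t\varphi}u\|_{L^2}\).  In
\(L^2(X_j,e^{2t\varphi_j})\), the range \(P_jH^2_0\) is closed.  Let \(\Pi_j\)
be the projection onto its orthogonal complement, and let
\(S_j=P_j^{-1}(1-\Pi_j)\).  These operators are bounded uniformly in \(t\), and
they commute with operators acting in the other variable.  Since
\(\Pi_1P_1f_2=0\), we have \(\Pi_1f_1=S_2\Pi_1P_2f_1=S_2\Pi_1f\).  Hence
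\(u_t=S_1f_1\) satisfies
\[
  P_1u_t=f_1-S_2\Pi_1f,\qquad P_2u_t=f_2+S_1f,
\]
and \(\|P_ju_t-f_j\|_t\le Ce^{tc_1}\).  The norms \(\|\cdot\|_t\) and
\(\|\cdot\|_{t+1}\) are uniformly equivalent, so the Carleman estimate in \(x\)
gives \(\|u_{t+1}-u_t\|_t\le Ce^{tc_1}\).  Therefore \(u_t\) converges in
\(L^2_{\mathrm{loc}}(\{\varphi>c_1\})\) as \(t\to\infty\) through the integers.
By ellipticity of \(P_1+P_2\), it converges there in \(H^2_{\mathrm{loc}}\).
The limit \(u\) satisfies \(P_ju=P_jk\), and it vanishes on
\(\{\varphi>c_2\}\) because \(\|u_t\|_t\le Ce^{tc_2}\).  Take
\(\widetilde k=k-u\).
\end{proof}

\subsection{Continuation at a fixed distance from the diagonal}

\begin{proposition}
\label{prop:initial}
Let \(d_0>0\).  For all small \(\delta\), the kernel \(K\) extends as a
bisolution to \(\{|x|,|y|<40,\ |x-y|>d_0\}\), and \(H\to0\) in \(C^2\) on this
set as \(\delta\to0\).
\end{proposition}

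\begin{proof}
Choose a M\"obius map that sends the upper half-space to the unit ball, \(0\)
to \(-e_n\), \(\infty\) to \(e_n\), and \(B(0,50)\) into \(N=B(-e_n,1/2)\).  We
use it as a coordinate system in this proof only.  After multiplication by a
fixed positive function, \(L\) and \(L'\) have principal coefficients tending
to \(I\) in \(C^1\), and bounded lower order coefficients, on compact subsets
of \(\R^n\setminus\{e_n\}\).  The set \(U\) is the exterior of a ball that
tends to the unit ball.  It suffices to treat \(x,y\in N\) with \(|x-y|>d\),
for a given \(d\in(0,1)\).

\emph{Step 1: The weights.}
For a unit vector \(e\) and a small \(\gamma>0\), set
\[
  \psi_e(x)=e\cdot(x-e_n)+\gamma\log|x-e_n|+\gamma|x-e_n|^2
\]
on \(X=\{|x|<20,\ |x-e_n|>\exp(-100/\gamma)\}\).  The Hessian of the logarithm
has nonnegative trace on every two-plane, so
\(\tr_\Pi\nabla^2\psi_e\ge4\gamma\).  The only critical point in
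\(\overline X\) has the form \(e_n-te\) with \(t>0\), and there
\(\psi_{e'}>\psi_e\) for every unit vector \(e'\ne e\).

Fix \(e'\) with \(0<|e'-e|<\gamma\).  Apply \eqref{eq:classical-carleman} for
\(\psi_e\) and for \(\psi_{e'}\), in each case after cutting off a small
neighborhood of the critical point.  Each cutoff error is supported where the
other weight is strictly larger, and is absorbed when the two estimates are
added; this device is from \cite{Burq}.  Thus
\(\varphi_1=\max(\psi_e,\psi_{e'})\) is a Carleman weight for \(L\), uniformly
for small \(\delta\).  Likewise \(\varphi_2=\max(\psi_{-e},\psi_{-e'})\) is one
for \(L'\).  Their sum satisfies \(\varphi\le(x-y)\cdot e+O(\gamma)\) on
\(X\times X\).  On \(X'\times X'\), where \(X'=\{|x|<15,\ x_n<0\}\), we have
\(\varphi=(x-y)\cdot e+O(\gamma)\).

\emph{Step 2: Extension.}
Let \(Z\) consist of the points of \(\overline X\times\overline X\) with
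\(|x|,|y|\le1.1\) or \(|x-y|\le d/4\).  Let \(k\) be \eqref{eq:cross}
multiplied by a cutoff that equals one off \(Z\) and vanishes near the diagonal
and near \(\{|x|,|y|\le1.05\}\).  For small \(\gamma\), Lemma
\ref{lem:hartogs} applies with \(c_1=d/2\) and \(c_2=3\), since \(\varphi<0\)
when either variable is on the inner boundary of \(X\).  We obtain a bisolution
\(K_e\) on the convex set
\[
  W_e=\{(x,y)\in X'\times X':(x-y)\cdot e>d\},
\]
equal to \(K\) where \((x-y)\cdot e>4\).

\emph{Step 3: Compatibility.}
By unique continuation, \(K_e=G\) on the convex set
\(W_e\cap\{x_n,y_n<-2\}\).  For \((x,y)\in W_e\cap(N\times N)\), the path
\((x-te_n,y-te_n)\), \(0\le t\le2\), stays in \(W_e\) and ends in that set.  If
\(x\) or \(y\) belongs to \(U\), it remains in \(U\) along the path.  Unique
continuation along these paths shows that the \(K_e\) agree with each other and
with \eqref{eq:cross} on \(N\times N\).

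Finally, \(K_e\) is locally bounded uniformly in \(\delta\).  Every limit as
\(\delta\to0\) is harmonic on \(W_e\) and equals \(G_0\) on an open subset.
Hence \(K_e\to G_0\) in \(C^2_{\mathrm{loc}}\), and \eqref{eq:green-limit}
gives the last assertion.
\end{proof}

\section{A conformal metric of negative curvature}
\label{sec:geometry}

Several parameters will be used.  A small \(\delta_0\) and a large \(\lambda\),
depending only on \(n\) and \(\eps\), are fixed in Lemmas \ref{lem:distance}
and \ref{lem:carleman}.  We then fix \(\nu>0\) and an integer \(J\) with
\begin{equation}
  \nu\lambda\le\eps/100,\qquad \nu J\ge s+3 .
  \label{eq:parameters}
\end{equation}
Next we choose \(p\) large, then \(\rho_0\) small, and finally \(\delta\)
small.  A further parameter \(\vt\in(0,1/2]\) will tend to zero with all the
others fixed.  Constants, including those implied by \(\lesssim\), \(\simeq\)
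and \(O(\cdot)\), are independent of \(p,\rho_0,\delta,\vt\).  The letter
\(\eta\) denotes any quantity that can be made arbitrarily small, uniformly in
\(\vt\), by the choice of \(\rho_0\) and then \(\delta\).

\subsection{Three radii}

We work on the first of the two convex sets
\[
  Y=\{y_n>-\tfrac14,\ |y+e_n|<5\},\qquad
  Y^+=\{y_n>-\tfrac12,\ |y+e_n|<6\}.
\]
On \(Y^+\) put
\begin{equation}
  \omega(y)=\frac12-\frac1{|y+e_n|},\qquad
  \rho=\rho_0f_\vt(\omega)^p,\qquad r=\rho^{1-\nu},\qquad
  \ell=\rho^{1-2\nu},
\end{equation}
where \(f_\vt(t)=\vt\log(1+e^{t/\vt})\).  Then \(\rho\le\rho_0\) and
\(\rho\ll r\ll\ell\).  The tubes will have radius \(\rho\), the moments of
\(H\) will be taken at radius \(r\), and the coefficients will be smoothed at
scale \(\ell\).  As \(\vt\to0\), all three tend to zero locally uniformly on
\(\{\omega<0\}\), which contains the origin.

For \(t\le1/3\), direct differentiation gives
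\[
  0\le f_\vt f_\vt''\le(f_\vt')^2\le1,\qquad (\log f_\vt)'\ge\tfrac12,\qquad
  |(\log f_\vt)^{(j)}|\le C_j\bigl((\log f_\vt)'\bigr)^j .
\]
Hence \(\tau=|\nabla\log\rho|\) satisfies
\begin{equation}
  p\lesssim\tau\le\rho^{-\nu/4},\qquad
  |\nabla^j\log\rho|\le C_j\tau^j/p\quad(j\ge2).
  \label{eq:tau}
\end{equation}
For the upper bound on \(\tau\) we used \(\tau\lesssim p\rho^{-1/p}\), with
\(p\ge8/\nu\) and \(\rho_0\) small.  In particular \(\tau^2\ell\le\eta\), and
the three radii are almost constant on balls of radius \(O(\ell)\).  We write
\begin{equation}
  \nv{u}=\|r^{-s}u\|_{L^2(Y)} .
\end{equation}

Two parts of \(Y^+\) need no further analysis.  For \(y_n<-1/8\) we have
\(y\in U\), so \(b\) and \(H\) vanish.  In the \emph{outer layer}
\(\{|y+e_n|>3\}\) we have \(\rho\ge6^{-p}\rho_0\) for every \(\vt\).  We apply
Proposition \ref{prop:initial} with \(10d_0\) smaller than both this number and
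the minimum of \(\rho\) for \(\vt=1/2\).  Then \(b\) and \(H\) contribute only
\(\eta\) to the estimates below when \(y\) is in the outer layer.  Fix a smooth
function \(\chi_1(y)\) that equals one for \(|y+e_n|\le4\) and zero for
\(|y+e_n|\ge9/2\).

\subsection{A potential that dominates the curvature}

For the rest of this section assume that
\begin{equation}
  \nv{b}\le\delta_0 .
  \label{eq:b-small}
\end{equation}
Let \(k=\lfloor s\rfloor\) and define a measure on \(Y^+\) by
\[
  d\mu(x)=\Biggl(r(x)^{-2s}|b(x)|^2+
  \sum_{c\in\{a,b\}}\int_{Y^+}
  \frac{|\nabla^kc(x)-\nabla^kc(x')|^2}{|x-x'|^{n+2(s-k)}}\,dx'\Biggr)dx .
\]
Its mass is at most \(\delta_0^2+\eta\le2\delta_0^2\).  Set
\begin{equation}
\begin{aligned}
  w(y)&=\int\bigl(|y-x|^2+\ell(x)^2\bigr)^{\eps/2}\,d\mu(x),\\
  m(y)&=\int\bigl(|y-x|^2+\ell(x)^2\bigr)^{\eps/2-1}\,d\mu(x).
\end{aligned}
\end{equation}
Choose \(\phi\in C_c^\infty(B(0,1))\) with integral one and vanishing moments
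of orders \(1,\dots,k\), and put
\[
  \widehat a(y)=\int a(y-\ell(y)z)\phi(z)\,dz .
\]

\begin{lemma}
\label{lem:potential}
The following estimates hold within distance \(1/10\) of \(Y\), for every fixed
\(j\ge2\) and every two-plane \(\Pi\).
\begin{enumerate}[label=(\alph*)]
  \item \(\tr_\Pi\nabla^2w\ge\eps^2m\), \(|w|\lesssim\delta_0^2\),
  \(|\nabla w|^2\lesssim\delta_0^2m\), and
  \(|\nabla^jw|\lesssim\ell^{2-j}m\).
  \item \(m\lesssim\ell^{\eps-2}\) and \(|\nabla m|\lesssim m/\ell\).
  \item \(|\nabla^j\widehat a|\lesssim\ell^{2-j}(1+\sqrt m)\).
  \item For \(c=a\) and \(c=a'\),
  \[
    |c-\widehat a|+\ell|\nabla(c-\widehat a)|
    \lesssim\ell^{2+\eps/2}\sqrt m\lesssim\ell^{1+\eps}\le\rho .
  \]
  In particular \(|\widehat a-I|+|\nabla\widehat a|\le\eta\).
\end{enumerate}
The constants do not depend on \(\delta_0\le1\).
\end{lemma}

\begin{proof}
For \(z=y-x\) and \(Q=|z|^2+\ell(x)^2\),
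\[
  \nabla_y^2Q^{\eps/2}
  =\eps Q^{\eps/2-1}\Bigl(I-(2-\eps)\frac{z\otimes z}{Q}\Bigr).
\]
The trace of this matrix on a two-plane is at least \(\eps^2Q^{\eps/2-1}\).
Also \(|\nabla_yQ^{\eps/2}|^2\lesssim Q^{\eps/2-1}\).  Since \(\ell\) is
\(1\)-Lipschitz, \(Q\simeq|z|^2+\ell(y)^2\).  Integration against \(\mu\) and
the Cauchy--Schwarz inequality give (a) and (b).  They also give
\begin{equation}
  \mu(B(y,\varrho))\lesssim\varrho^{2-\eps}m(y),\qquad \varrho\ge\ell(y).
  \label{eq:mass}
\end{equation}

By the fractional Poincar\'e and Sobolev inequalities, for
\(\ell(y)\le\varrho\le1/10\) there is a polynomial \(P_\varrho\) of degree at
most \(k\) such that, on \(B(y,\varrho)\),
\[
  |a-P_\varrho|+\varrho|\nabla(a-P_\varrho)|
  \lesssim\varrho^{1+\eps}\mu(B(y,\varrho))^{1/2}
  \lesssim\varrho^{2+\eps/2}\sqrt{m(y)} .
\]
Comparing consecutive dyadic radii gives, for \(j\ge2\),
\[
  |\nabla^jP_{2\ell}(y)|
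  \lesssim1+\sum_\varrho\varrho^{2-j+\eps/2}\sqrt m
  \lesssim\ell^{2-j}(1+\sqrt m).
\]
Near \(y\), the function \(\widehat a-P_{2\ell}\) is the mollification of
\(a-P_{2\ell}\), so its derivatives of order \(j\ge0\) are
\(O(\ell^{2-j+\eps/2}\sqrt m)\).  This proves (c), and (d) for \(c=a\).

Finally, let \(B=B(y,\ell)\).  Since \(r\le\ell\), we have
\(\|b\|_{L^2(B)}\lesssim\ell^s\mu(B)^{1/2}\).  The Sobolev inequality gives
\(|b|+\ell|\nabla b|\lesssim\ell^{1+\eps}\mu(B)^{1/2}\) on \(B\), and
\eqref{eq:mass} proves (d) for \(c=a'\).
\end{proof}

\subsection{The distance function}

Put \(W=w-\log\rho\) and define
\begin{equation}
  \widetilde g=e^{2W}\widehat a^{-1},\qquad
  \widetilde g_1=e^{2W}a^{-1},\qquad
  \widetilde g_2=e^{2W}(a')^{-1},\qquad
  \kappa=\rho^2(p+m).
\end{equation}
The metric \(\widetilde g\) is smooth.  For \(y\in Y\) and
\(|x-y|\le4r(y)\), let \(D(x,y)\) be its distance function in
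\(B(y,\ell(y))\).  Functions such as \(\rho\) and \(\kappa\) are evaluated at
\(y\) unless stated otherwise.  In the rest of this section and in Section
\ref{sec:carleman}, geometric operations on functions of \((x,y)\) refer to
\(\widetilde g\oplus\widetilde g\).  We write \(V^\perp\) for the component of
a vector orthogonal to both \((\nabla_xD,0)\) and \((0,\nabla_yD)\).

\begin{lemma}
\label{lem:distance}
Let \(\delta_0\) be small and \(p\) large.  For \(y\in Y\) and
\(0<|x-y|\le4r\):
\begin{enumerate}[label=(\roman*)]
  \item \(0.9\le\rho D/|x-y|\le1.1\), \(|\nabla^2D|\lesssim1/D\),
  \(|\nabla\kappa|\lesssim\kappa/D\), and \(\kappa D^2\le\eta\);
  \item \(\nabla^2D(V,V)\ge c\kappa D|V^\perp|^2\);
  \item \(\theta=\Delta_xD-\Delta_yD\) satisfies
  \(|\theta|/D+|\nabla\theta|\le\eta\kappa\);
  \item \(|\widetilde g_j-\widetilde g|
  +|\nabla(\widetilde g_j-\widetilde g)|\le\eta\kappa\) at \(x\) and at \(y\).
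\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\alpha=\ell^2(\tau^2+m)\), so that \(\alpha\le\eta\).  In the coordinates
\((x-y)/\ell\), the metric \(\ell^{-2}e^{-2W(y)}\widetilde g\) is close to the
Euclidean metric on the unit ball.  By \eqref{eq:tau} and Lemma
\ref{lem:potential}, its first derivatives are \(O(\sqrt\alpha)\), and its
derivatives of any fixed higher order are \(O(\alpha)\).  Thus \(D^2\) is
smooth, and (i) follows from Lemma \ref{lem:potential}(a),(b).  Part (iv)
follows from Lemma \ref{lem:potential}(d), since
\(\ell^{2+\eps/2}\le\eta\rho^2\).

To prove (iii), remove the first derivatives of the rescaled metric at the
origin by a quadratic change of coordinates.  The metric is then within
\(O(\alpha)\) of a constant metric in any fixed \(C^j\) norm.  Let \(d\) be its
distance function.  The smooth function \(q(x,y)=\Delta_x(d^2/2)-n\) is
\(O(\alpha)\) in \(C^3\) and is \(O(d^2)\) near the diagonal.  Its quadratic
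part at the diagonal is even in \(x-y\).  Hence \(q(x,y)-q(y,x)\) is
\(O(\alpha d^3)\), with gradient \(O(\alpha d^2)\).  This difference equals
\(d(\Delta_xd-\Delta_yd)\).  Scaling back gives
\[
  |\theta|/D+|\nabla\theta|\lesssim\rho^2(\tau^2+m)\frac{|x-y|}{\ell}
  \lesssim\rho^{\nu}\tau^2\kappa\le\eta\kappa .
\]

For (ii), let \(\widehat g=\widehat a^{-1}\).  The sectional curvature of
\(\widetilde g\) on a plane \(\Pi\) is
\begin{equation}
  e^{-2W}\bigl(\sec_{\widehat g}(\Pi)-\tr_\Pi\nabla^2W
  -|(\nabla W)_{\Pi^\perp}|^2\bigr),
  \label{eq:sectional}
\end{equation}
where the expression in parentheses is computed with \(\widehat g\).  We have
\(|\sec_{\widehat g}|\lesssim1+\sqrt m\).  The formula
\(\nabla^2|z|^{-1}=|z|^{-3}(3z\otimes z/|z|^2-I)\) shows that
\[
  -\tr_\Pi\nabla^2\omega\ge c-C|(\nabla\omega)_{\Pi^\perp}|^2 .
\]
This remains true for \(\widehat g\), which is \(C^1\) close to the Euclidean
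metric.  Since \(\log f_\vt\) is concave and \(p(\log f_\vt)'\ge p/2\), it
follows for large \(p\) that
\[
  -\tr_\Pi\nabla^2\log\rho+\tfrac12|(\nabla\log\rho)_{\Pi^\perp}|^2\ge cp .
\]
For small \(\delta_0\), Lemma \ref{lem:potential}(a) gives
\(\tr_\Pi\nabla^2w-|\nabla w|^2\ge\eps^2m/2-C\) with respect to
\(\widehat g\).  Therefore \eqref{eq:sectional} is at most \(-c\kappa\) when
\(p\) is large.

Let \(\mathcal J\) be the normal Jacobi field along the geodesic from \(x\) to
\(y\) whose end values are the two components of \(V^\perp\).  The second
variation formula gives
\[
  \nabla^2D(V,V)\ge\int_0^D\bigl(|\mathcal J'|^2+c\kappa|\mathcal J|^2\bigr).
\]
Since \(\sup|\mathcal J|^2\le2D^{-1}\int|\mathcal J|^2+2D\int|\mathcal J'|^2\)
and \(\kappa D^2\le1\), this proves (ii).
\end{proof}

\subsection{Continuation into the tubes}

For \(1/4\le t\le1\), let
\[
  \mathcal U_\vt(t)=\bigl(B(0,40)\times Y\bigr)\setminus
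  \{|x-y|\le r,\ D\le t\}.
\]
The slices of this set with \(y\) fixed are connected.  Hence there is at most
one bisolution on it that agrees with \(K\) for \(|x-y|>1\).  If it exists, it
equals \(G\) for \(y\in U\), and it equals the kernel of Proposition
\ref{prop:initial} for \(y\) in the outer layer.

\begin{proposition}
\label{prop:sliding}
Assume \eqref{eq:b-small}.  If \(K\) extends to \(\mathcal U_\vt(3/4)\), then
it extends to \(\mathcal U_\vt(1/2)\).
\end{proposition}

\begin{proof}
By uniqueness, there is a least \(t\in[1/2,3/4]\) such that \(K\) extends to
\(\mathcal U_\vt(t)\).  We show that \(K\) extends across every point
\((x_0,y_0)\) of \(\{D=t\}\).

Use normal coordinates for \(\widetilde g\) at \(x_0\) and \(y_0\), with last
axes along \(\nabla_xD\) and \(\nabla_yD\).  Put
\[
  \varphi_1(z)=\varphi_2(z)=z_n+c_0\kappa(2|z'|^2-z_n^2),
  \qquad \kappa=\kappa(y_0).
\]
If the constant \(c_0\) is small, Lemma \ref{lem:distance}(ii) and Taylor's
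formula give
\begin{equation}
  \varphi(x,y)=\varphi_1(x)+\varphi_2(y)
  \le D-t-\tfrac12c_0\kappa(|x|^2+|y|^2)
  \label{eq:support}
\end{equation}
near the origin.  At the origin, the trace in \eqref{eq:hormander} equals
\(2c_0\kappa\) for \(\widetilde g\).  By Lemma \ref{lem:distance}(iv) it is
positive for \(\widetilde g_1\) and \(\widetilde g_2\).  Thus
\(\varphi_1,\varphi_2\) are Carleman weights for \(L,L'\) on a small cube
\(X\).

For small \(\gamma>0\), multiply \(K\) by a cutoff that vanishes for
\(D\le t+\gamma\) and equals one for \(D\ge t+2\gamma\).  By
\eqref{eq:support}, Lemma \ref{lem:hartogs} applies with
\(Z=\{D\le t+2\gamma\}\), some \(c_1<0\), and \(c_2=2\gamma\).  It gives a
bisolution on \(\{\varphi>c_1\}\).  By unique continuation, this bisolution
equals \(K\) on the connected set \(\{\varphi>0\}\subset\{D>t\}\), and then on
a one-sided neighborhood of \((x_0,y_0)\) in \(\{D>t\}\).

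These local extensions agree near \(\{D=t\}\), again by unique continuation.
The extension to \(\{D>1/4\}\) is already known for \(y\) outside a compact
subset of \(Y\).  Hence \(K\) extends to \(\mathcal U_\vt(t')\) for some
\(t'<t\), and so \(t=1/2\).
\end{proof}

\section{Estimates near the diagonal}
\label{sec:estimates}

Suppose that \(K\) extends to \(\mathcal U_\vt(3/4)\).  For \(y\in Y\), define
\begin{equation}
\begin{aligned}
  h(\varrho)&=\varrho^{n-2}\sup_{\varrho\le|x-y|\le2\varrho}|H(x,y)|,\\
  \hh&=\sup_{4\rho\le\varrho\le12}
  \min\bigl\{(\varrho/r)^{J+1/2},(\varrho/r)^{-1/2}\bigr\}\,h(\varrho).
\end{aligned}
\end{equation}
In Sections \ref{sec:carleman} and \ref{sec:moments} we assume that
\begin{equation}
  \nv{b}\le\delta_0,\qquad K\text{ extends to }\mathcal U_\vt(3/4),\qquad
  \nv{r\hh}\le\delta_0,
  \label{eq:bootstrap}
\end{equation}
and we prove that the two norms are in fact much smaller.

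To control derivatives at radius \(r\), put
\[
  h_2(y)^2=\sum_{j\le2}r^{n-4+2j}\int_{r<|x-y|<2r}|\partial_y^jH(x,y)|^2\,dx .
\]
The interior \(H^2\) estimate in \(y\) for \eqref{eq:H}, summed over balls of
radius comparable to \(r\), gives
\begin{equation}
  \nv{rh_2}\lesssim\nv{r\hh}+\nv{rb}.
  \label{eq:h2}
\end{equation}
Fix a smooth \(\chi_0\) equal to one on \([0,5/4]\) and to zero on
\([7/4,\infty)\), and write \(\chi_\varrho=\chi_0(|x-y|/\varrho)\).  Every
\(\partial_y^jH\) solves \(L_xu=0\).  Hence, on the support of \(d\chi_r\),
\begin{equation}
  |\partial_x^i\partial_y^jH|\lesssim r^{2-n-i-j}h_2,\qquad i\le3,\quad j\le2 .
  \label{eq:shell}
\end{equation}

\subsection{An ultrahyperbolic Carleman estimate}
\label{sec:carleman}

Normalize the two inverse metrics by
\[
  c_1=\frac{\widetilde g_1^{-1}(x)}{|d_xD|^2_{\widetilde g_1}},\qquad
  c_2=\frac{\widetilde g_2^{-1}(y)}{|d_yD|^2_{\widetilde g_2}},
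\]
and let \(Q_1=\diver_x(c_1d_x)\) and \(Q_2=\diver_y(c_2d_y)\).  On
\(\{D\ge1\}\), each \(c_j\) differs from \(\widetilde g^{-1}\) by at most
\(\eta\kappa\) in \(C^1\).  The normalization makes every level set of \(D\)
exactly characteristic for \(Q=Q_1-Q_2\).

\begin{lemma}
\label{lem:carleman}
There is \(\lambda\ge10\), depending only on \(n\) and \(\eps\), with the
following property.  Let \(v\) be a \(C^2\) function on \(\{D\ge1\}\) with
compact support in \(\{y\in Y,\ |x-y|\le2r\}\).  Put \(u=(D-1)^\lambda v\) and
\(\beta=\lambda/(D-1)\).  Then
\begin{equation}
  E:=\int\kappa D\beta\,\bigl(|\nabla u|^2+\beta^2u^2\bigr)
  \lesssim\int(D-1)^{2\lambda}\bigl(|Q_1v|^2+|Q_2v|^2\bigr).
  \label{eq:carleman}
\end{equation}
\end{lemma}

\begin{proof}
Put \(F_j=(D-1)^\lambda Q_jv\) and \(\zeta=\kappa D\beta\).  We repeatedly use
\(D\beta\ge\lambda\) and \(\zeta\beta^{-2}\le\kappa D^2\le1\).  There are no
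boundary terms, because \(u\) vanishes to high order at \(D=1\).

\emph{Step 1: The transverse derivatives.}
Let \(\mathfrak c=c_1\oplus(-c_2)\) and \(N=\mathfrak c\,dD\).  Then \(ND=0\),
and \(\theta_1=\diver N\) satisfies \(|\theta_1-\theta|\le\eta\kappa\).
Conjugation gives
\[
  Qu+Tu=F_1-F_2+\beta(\theta_1-\theta)u,\qquad Tu=-2\beta Nu-\beta\theta u .
\]
Integration by parts yields
\begin{align*}
  \int Qu\,Tu=\int\Bigl[&2\mathfrak c^{ij}\nabla_j(\beta N^k)\,u_iu_k
  -\beta(\nabla_N\mathfrak c)(du,du)\\
  &+\beta(\theta-\theta_1)\,\mathfrak c(du,du)
  +u\,\mathfrak c(du,d(\beta\theta))\Bigr].
\end{align*}
Let \(V=(\nabla_xu,-\nabla_yu)\).  Since \(d\beta=-\lambda^{-1}\beta^2dD\), the
integrand equals
\[
  2\beta\nabla^2D(V,V)-\frac2\lambda(\beta Nu)^2
  -\frac1\lambda\beta^2\theta u\,Nu
  +O\bigl(\eta\kappa\beta|\nabla u|^2+\beta|\nabla\theta||u||\nabla u|\bigr).
\]
By Lemma \ref{lem:distance}(iii), the last term has integral at most
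\(\eta E\), and so do \((\beta\theta u)^2\) and
\((\beta(\theta_1-\theta)u)^2\).  Now use
\[
  \|Qu+Tu\|^2\ge\|Tu\|^2+2\int Qu\,Tu,\qquad
  \|Tu\|^2\ge2\|\beta Nu\|^2-\|\beta\theta u\|^2 .
\]
For \(\lambda\ge10\), the positive term \(2\|\beta Nu\|^2\) absorbs the other
terms containing \(Nu\).  Lemma \ref{lem:distance}(ii) then gives
\begin{equation}
  \int\zeta|(\nabla u)^\perp|^2\lesssim\|F_1\|^2+\|F_2\|^2+\eta E .
  \label{eq:transverse}
\end{equation}

\emph{Step 2: The remaining derivatives.}
Let \(n_1=c_1d_xD\), so that \(n_1D=1\), and let
\(E_1=\int\zeta(|\nabla_xu|^2+\beta^2u^2)\).  We have
\[
  F_1=Q_1u-2\beta n_1u
  +\bigl((1+\lambda^{-1})\beta^2-\beta\diver_xn_1\bigr)u .
\]
The derivatives of \(c_1\), \(n_1\), \(\log\beta\) and \(\log\zeta\) are
\(O(\beta/\lambda)\), with constants independent of \(\lambda\).  Multiply by
\(\zeta u\), and separately by \(\zeta\beta^{-1}n_1u\), and integrate by parts
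in \(x\).  In the second calculation, the terms \(Q_1u\) and \(\beta^2u\)
contribute only through the derivatives just listed.  We obtain
\[
  \Bigl|\int\zeta\bigl(c_1(d_xu,d_xu)-\beta^2u^2\bigr)\Bigr|
  +\int\zeta(n_1u)^2\le\frac C\lambda E_1+C\|F_1\|E_1^{1/2}.
\]
Since \(|\nabla_xu|^2\lesssim|(\nabla u)^\perp|^2+(n_1u)^2\), a sufficiently
large \(\lambda\) gives
\[
  E_1\lesssim\int\zeta|(\nabla u)^\perp|^2+\|F_1\|^2 .
\]
The same argument applies in \(y\).  Adding the two inequalities and using
\eqref{eq:transverse} proves the lemma.
\end{proof}

\begin{proposition}
\label{prop:polynomial}
Under \eqref{eq:bootstrap}, \(h(4\rho)\lesssim\rho^{-2}\) on \(Y\).
\end{proposition}

\begin{proof}
Let \(v=e^{-(n-2)(W(x)+W(y))/2}H\).  The conformal transformation law for the
Laplacian shows that this factor removes the first order terms containing
\(dW\).  Thus \eqref{eq:H} gives
\[
  |Q_1v|+|Q_2v|\lesssim(\rho+\eta\kappa)|\nabla v|
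  +\rho^2(\tau^2+m)|v|+|b|D^{-n}.
\]
Here \(\rho\le\sqrt{\kappa/p}\).  For \(|x-y|\le2r\) we also have
\[
  \rho^2(\tau^2+m)D\lesssim r(\tau^2+\sqrt m)\sqrt\kappa\le\eta\sqrt\kappa .
\]
Apply Lemma \ref{lem:carleman} to \(\chi_1\chi_rv\).  For large \(p\), the
first and zeroth order terms are absorbed by \(E\).  By \eqref{eq:shell}, the
terms containing derivatives of \(\chi_r\) are \(O(D^{-n}h_2)\).  Those
containing derivatives of \(\chi_1\) contribute \(\eta\).  The volume element
is comparable to \(\rho^{-2n}dx\,dy\), and we may assume \(2\lambda>n\).
Integration in \(x\) gives
\[
  E\lesssim\int_Y(r/\rho)^{2\lambda}r^{-n}\bigl(h_2^2+|b|^2\bigr)\,dy+\eta .
\]
By \eqref{eq:parameters},
\((r/\rho)^{2\lambda}r^{-n}\le r^{-n-2\eps}=r^{2-2s}\).  Hence
\(E\lesssim1\) by \eqref{eq:h2} and \eqref{eq:bootstrap}.

Since \(\kappa\ge\rho^2\), the energy \(E\) bounds \(\int\rho^{-2}H^2\,dx\,dy\)
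over the set where \(2\le D\le10\) and \(\chi_1=1\).  The interior estimate for
the bisolution \(K=G+H\), on balls of radius \(c\rho\) in \(\R^{2n}\), now
gives \(|H|\lesssim\rho^{-n}\) for \(4\rho\le|x-y|\le8\rho\) and \(y\) outside
the outer layer.  In that layer the bound follows from Proposition
\ref{prop:initial}.
\end{proof}

\subsection{The moment equations}
\label{sec:moments}

From now on all derivatives are Euclidean.  We first record two exact
identities.  If \(Lv=0\) within distance one of \(Y\), put
\[
  T_yv=-\int K(x,y)\,L_x(\chi_rv)\,dx=v(y)-\int H(x,y)\,L_x(\chi_rv)\,dx .
\]
Since \(L_xK=0\), the integral does not depend on the cutoff, which may
therefore be taken locally independent of \(y\).  It follows that
\(L'_yT_yv=0\).  Moreover, \(T_yv=v(y)\) for \(y\in U\).  Unique continuation
in \(y\) gives
\begin{equation}
  T_yv=v(y)\ \text{ for affine }v,\qquad
  T_yG(x,\cdot)=K(x,y)\ \text{ for }12\le|x-y|\le24 .
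  \label{eq:reproduction}
\end{equation}
For the second identity, note that \(Y\) has diameter at most \(10\).  That
identity implies
\begin{equation}
  h(12)\lesssim h(r)\le\hh .
  \label{eq:outer}
\end{equation}

Let \(\mathcal H_k\) be the space of homogeneous harmonic polynomials of degree
\(k\).  Write \(z=x-y\), \(A=\widehat a(y)^{1/2}\), and
\(L_0=\widehat a(y):\nabla_z^2\).  For \(P\in\mathcal H_k\), set
\(P_A(z)=P(A^{-1}z)\) and
\[
  \mathcal M_P[V](y)=\int V(y+z,y)\,L_0(\chi_rP_A)\,dz .
\]
The integrand is supported where \(d\chi_r\ne0\), because \(L_0P_A=0\).  The
\emph{moments} \(t_k(y)\in\mathcal H_k^*\) are defined by
\(t_k(P)=\mathcal M_P[H]\), with \(t_{-1}=0\).  By Lemma
\ref{lem:potential}(d), the coefficients of \(L_x-L_0\) are \(O(|z|)\) for
\(|z|\ge\rho\).

\begin{lemma}
\label{lem:multipoles}
Put \(\mathbf e=(\rho/r)^Jh(4\rho)\).  Then \(\nv{\mathbf e}\le\eta\), and on
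\(Y\)
\begin{equation}
  \hh\lesssim\sum_{k\le J}r^{-k}|t_k|+\mathbf e,\qquad
  r^{-1}|t_1|\lesssim r\hh,\qquad
  r^{-J-1}|t_{J+1}|\lesssim r\hh+\mathbf e .
  \label{eq:multipoles}
\end{equation}
\end{lemma}

\begin{proof}
Proposition \ref{prop:polynomial} and \eqref{eq:parameters} give
\(r^{-s}\mathbf e\lesssim\rho\), which proves the first assertion.

Suppose that the bound for \(\hh\) fails for arbitrarily small \(\rho_0\) and
\(\delta\).  After normalization, there is a sequence of solutions
\(H(\cdot,y)\) with \(\hh=1\), for which \(\mathbf e\), \(r\), \(\rho/r\),
\(\|a-I\|_{C^1}\) and \(r^{-k}t_k\), \(k\le J\), all tend to zero.  The terms
with \(\varrho=4\rho\) and \(\varrho=12\) in the definition of \(\hh\) tend to
zero, the latter by \eqref{eq:outer}.  Rescale by a radius \(\varrho\) at which
the supremum is attained, and divide by the maximum of \(|H|\) on the
corresponding annulus.  A subsequence converges to a nonzero harmonic function
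\(V\).  If \(\varrho\) stayed comparable to an endpoint, \(V\) would vanish on
an annulus.  Thus \(V\) is defined on \(\R^n\setminus\{0\}\).

If \(\varrho/r\to0\), then \(|V|\lesssim|z|^{3/2-n-J}\).  If
\(\varrho/r\to\infty\), then \(|V|\lesssim|z|^{5/2-n}\).  Neither exponent is
an integer, so expansion in spherical harmonics gives \(V=0\) in both cases.
Otherwise the first bound holds near zero and the second near infinity.  Then
\(V\) is a sum of multipoles \(P_k(z)|z|^{2-n-2k}\), with
\(P_k\in\mathcal H_k\) and \(k\le J\).  Its moments of these degrees vanish, so
again \(V=0\).  This contradiction proves the first inequality in
\eqref{eq:multipoles}.

For \(P\in\mathcal H_1\), \eqref{eq:reproduction} gives
\(t_1(P)=\int H\,(L_0-L_x)(\chi_rP_A)\), which proves the second.  For
\(P\in\mathcal H_{J+1}\), write
\[
  t_{J+1}(P)=\int H\,L_0(\chi_{4\rho}P_A)
  +\int(\chi_r-\chi_{4\rho})P_A\,(L_0-L_x)H .
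\]
The first term is \(O(\rho^{J+1}h(4\rho))\).  A dyadic annulus of radius
\(\varrho\le r\) contributes \(O(\varrho^{J+2}(r/\varrho)^{J+1/2}\hh)\) to the
second.  Summation proves the last inequality.
\end{proof}

For \(\mathcal H_{k-1}^*\)-valued functions, define
\((Xt)(P)=\sum_i\partial_{y_i}t(\partial_iP)\), \(P\in\mathcal H_k\).  This is
the conformal Killing operator on trace-free symmetric tensors.

\begin{lemma}
\label{lem:moment-equation}
For \(0\le k\le J+1\), the function \(f_k=\Delta t_k+2Xt_{k-1}\) satisfies
\[
  f_k(P)=b:\nabla^2P(0)+R_k(P),
\]
where the first term is present only for \(k=2\), and
\begin{equation}
  |R_k|\le\eta\bigl(|\nabla^2t_k|+|\nabla t_{k-1}|+r^{k-2}|b|\bigr)
  +Cr^{k-1}h_2 .
  \label{eq:remainder}
\end{equation}
\end{lemma}

\begin{proof}
Let \(\mathcal D=\nabla_x+\nabla_y\), the derivative in \(y\) at fixed \(z\).
From \(L_xH=0\), its first derivatives, and \eqref{eq:shell}, we get
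\(|L_0\mathcal D^jH|\lesssim r^{1-n-j}h_2\) for \(j=0,1\).  Hence, if \(\psi\)
is smooth and supported in \(\supp d\chi_r\),
\begin{equation}
  \Bigl|\int\mathcal D^jH\,L_0\psi\,dz\Bigr|\lesssim r^{1-j}h_2\sup|\psi|,
  \qquad j=0,1 .
  \label{eq:cutoff-free}
\end{equation}
We have
\[
  \mathcal DL_0(\chi_rP_A)=L_0\bigl((\mathcal D\chi_r)P_A\bigr)+O(r^{k-2}),
  \qquad \mathcal D^2L_0(\chi_rP_A)=O(r^{k-3}),
\]
because \(\tau^2+|\nabla^2\widehat a|\lesssim1/r\).  Since
\(|\mathcal D\chi_r|\lesssim\tau\le1/r\), \eqref{eq:cutoff-free} gives
\[
  \nabla t_k(P)=\mathcal M_P[\mathcal DH]+O(r^kh_2),\qquad
  \nabla^2t_k(P)=\mathcal M_P[\mathcal D^2H]+O(r^{k-1}h_2).
\]
Integration by parts in \(z\) and \eqref{eq:cutoff-free} also give
\[
  \mathcal M_P[(A\nabla_z)_i\mathcal DH]
  =-\mathcal M_{\partial_iP}[\mathcal DH]+O(r^{k-1}h_2).
\]
The derivative in \(y\) at fixed \(x\) is \(\mathcal D-\nabla_z\), and
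\(\mathcal M_P[L_0H]=O(r^{k-1}h_2)\).  Therefore
\begin{equation}
  \mathcal M_P[\widehat a:\nabla_y^2H]
  =\widehat a:\nabla^2t_k(P)+2\sum_i(A\nabla)_it_{k-1}(\partial_iP)
  +O(r^{k-1}h_2).
  \label{eq:moment-identity}
\end{equation}
By \eqref{eq:H} and \(|a'-\widehat a|\lesssim\rho\), the left side is
\(-b:\mathcal M_P[\nabla_y^2G]+O(r^{k-1}h_2)\).  By \eqref{eq:green-limit},
\[
  \mathcal M_P[\nabla_y^2G]=-\nabla^2P(0)+O(\eta r^{k-2}).
\]
Replacing \(\widehat a\) and \(A\) by \(I\) in \eqref{eq:moment-identity}
accounts for the other terms in \eqref{eq:remainder}.
\end{proof}

\begin{lemma}
\label{lem:korn}
If \(p\) is large and \(k\le J\), every \(\mathcal H_k^*\)-valued
\(t\in C^1_c(Y)\) satisfies
\[
  \nv{r^{1-k}\nabla t}+\nv{\tau r^{1-k}t}\lesssim\nv{r^{1-k}Xt}.
\]
\end{lemma}

\begin{proof}
Identify \(\mathcal H_k^*\otimes\C\) with the part of degree \(k\) of
\(\C[\zeta]/(\zeta\cdot\zeta)\), through the pairing \(q(\partial)P\).  The
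symbol of \(X\) at \(\xi\in\C^n\) is then multiplication by \(\xi\cdot\zeta\).
For \(n\ge3\) the quotient ring is an integral domain.  Hence
\(|X(\xi)t|\ge c|\xi||t|\) for all complex \(\xi\), and Plancherel's theorem
gives
\[
  \|\nabla u\|+|v|\|u\|\lesssim\|X(\nabla-v)u\|,\qquad v\in\R^n .
\]
Let \(\psi=(1-k-s)\log r\) and \(u=e^\psi t\).  By \eqref{eq:tau},
\(|\nabla\psi|\simeq\tau\) and \(|\nabla^2\psi|\lesssim\tau^2/p\).  Localize
\(u\) to balls of radius \(R/\tau\) and freeze \(\nabla\psi\) on each.  The
total error is \(O(R^{-1}+R/p)\|\tau u\|\), which is absorbed by choosing first
\(R\) and then \(p\) large.
\end{proof}

\begin{proposition}
\label{prop:improvement}
Under \eqref{eq:bootstrap}, \(\nv{b}+\nv{r\hh}\le\eta\).
\end{proposition}

\begin{proof}
For fixed \(\vt\), the following quantities are finite:
\begin{align*}
  \mathcal X&=\sum_{k\le J}
  \bigl(\nv{r^{1-k}\nabla t_k}+\nv{\tau r^{1-k}t_k}\bigr),&
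  \mathcal Y&=\sum_{k\le J+1}\nv{r^{2-k}\nabla^2t_k},\\
  \mathcal F&=\sum_{k\le J+1}\nv{r^{2-k}f_k},&
  \mathcal Z&=\nv{r\hh}.
\end{align*}

\emph{Step 1: The moments are controlled by \(b\).}
Lemma \ref{lem:korn}, applied to \(\chi_1t_k\), gives
\begin{equation}
  \mathcal X\lesssim\mathcal Y+\mathcal F+\eta .
  \label{eq:X}
\end{equation}
The definition of \(f_k\) also gives
\[
  \Delta^{k+1}t_k=\sum_{j\le k}(-2X)^{k-j}\Delta^jf_j .
\]
The operators on the right have order at most \(2k\), and the identity is
unchanged if a constant \(c\) is subtracted from \(t_k\).  The interior
estimate for \(\Delta^{k+1}\) on concentric balls therefore reads
\begin{equation}
  \|\nabla^2t_k\|_{L^2(B_\varrho)}
  \lesssim\varrho^{-2}\|t_k-c\|_{L^2(B_{2\varrho})}
  +\sum_{j\le k}\varrho^{k-j}\|f_j\|_{L^2(B_{2\varrho})}.
\end{equation}
For \(k\le J\), take \(\varrho=Rr\), let \(c\) be the mean of \(t_k\), and use
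Poincar\'e's inequality.  For \(k=J+1\), take \(\varrho=r\) and \(c=0\), and
use \eqref{eq:multipoles}.  Summing over balls with bounded overlap, on which
the weights are almost constant, gives
\[
  \mathcal Y\le CR^{-1}\mathcal X+C_R\mathcal F+C\mathcal Z+\eta .
\]
For a large fixed \(R\), this and \eqref{eq:X} imply
\(\mathcal X+\mathcal Y\lesssim\mathcal F+\mathcal Z+\eta\).

By Lemma \ref{lem:moment-equation} and \eqref{eq:h2},
\[
  \mathcal F\lesssim\nv b+\eta(\mathcal X+\mathcal Y)+\mathcal Z .
\]
By Lemma \ref{lem:multipoles} and \(\tau\gtrsim p\), we have
\(\mathcal Z\lesssim\mathcal X/p+\eta\).  For large \(p\) we conclude that
\begin{equation}
  \mathcal X+\mathcal Y+p\mathcal Z\lesssim\nv b+\eta .
  \label{eq:moments-by-b}
\end{equation}

\emph{Step 2: The function \(b\) oscillates at scale \(r\).}
Let \(P_b(y)\in\mathcal H_2\) be the quadratic form given by the Euclidean
trace-free part of \(b(y)\).  Since \(\tr(a^{-1}b)=0\) and \(a\) is close to
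\(I\), we have \(b:\nabla^2P_b\ge|b|^2\).  Lemma \ref{lem:moment-equation}
gives
\[
  \nv b^2\le\int\chi_1r^{-2s}\,(\Delta t_2+2Xt_1-R_2)(P_b)\,dy+\eta .
\]
Integrate by parts once in the first two terms.  This yields
\[
  \nv b^2\lesssim\bigl(\nv{r\nabla b}+\nv{\tau rb}\bigr)
  \bigl(\nv{r^{-1}\nabla t_2}+\nv{r^{-1}t_1}\bigr)+\nv b\nv{R_2}+\eta .
\]
By \eqref{eq:multipoles} and \eqref{eq:moments-by-b}, the second factor in the
first term is \(O(\nv b+\eta)\).  By \eqref{eq:remainder}, \eqref{eq:h2} and
\eqref{eq:moments-by-b}, we have
\(\nv{R_2}\lesssim(p^{-1}+\eta)\nv b+\eta\).  Since \(\tau r\le\eta\), for
large \(p\) it follows that
\begin{equation}
  \nv b\lesssim\nv{r\nabla b}+\eta .
  \label{eq:oscillation}
\end{equation}

\emph{Step 3: Conclusion.}
Let \(B\) be a ball of radius \(r\), and let \([\,\cdot\,]_{H^s(B)}\) be the
Gagliardo seminorm.  For every \(\gamma>0\),
\[
  \|r\nabla b\|_{L^2(B)}\le\gamma\|b\|_{L^2(B)}+C_\gamma r^s[b]_{H^s(B)} .
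\]
Multiply by \(r^{-s}\) and sum the squares over a cover with bounded overlap.
For small \(\gamma\), \eqref{eq:oscillation} gives
\(\nv b\lesssim\|b\|_{H^s(Y^+)}+\eta\).  The first term tends to zero with
\(\delta\).  The bound for \(\mathcal Z\) now follows from
\eqref{eq:moments-by-b}.
\end{proof}

\subsection{The local uniqueness theorem}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Fix the parameters so that the bound in Proposition \ref{prop:improvement} is
at most \(\delta_0/2\).  Call \(\vt\) \emph{good} if
\[
  \nv b\le\delta_0/2,\qquad K\text{ extends to }\mathcal U_\vt(1/2),\qquad
  \nv{r\hh}\le\delta_0/2 .
\]
By Propositions \ref{prop:sliding} and \ref{prop:improvement}, every \(\vt\)
satisfying \eqref{eq:bootstrap} is good.  By Proposition \ref{prop:initial},
\(\vt=1/2\) is good if \(\delta\) is small.

Let \(\vt_*\) be the infimum of the numbers \(\vt\) such that all of
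\([\vt,1/2]\) is good, and suppose that \(\vt_*>0\).  Near \(\vt_*\), the norm
\(\nv b\) and the metric \(\widetilde g\) depend continuously on \(\vt\), the
latter uniformly in the base point.  Choose a good \(\vt_1\) close to
\(\vt_*\).  For every \(\vt\) close to \(\vt_*\), we then have
\(\nv b\le\delta_0\) and
\(\mathcal U_\vt(3/4)\subset\mathcal U_{\vt_1}(1/2)\).  The norm \(\nv{r\hh}\)
is computed from the one kernel on \(\mathcal U_{\vt_1}(1/2)\), so it too is
continuous in \(\vt\).  Thus \eqref{eq:bootstrap} holds in a neighborhood of
\(\vt_*\), which is a contradiction.

Hence \(\|r^{-s}b\|_{L^2(Y)}\le\delta_0\) for all \(\vt\).  Letting
\(\vt\to0\) gives \(b=0\) near the origin.  There \(\sigma_2=c\sigma_1\) for a
scalar function \(c\).  Taking the divergence gives \(\sigma_1\nabla c=0\), and
\(c=1\) on \(U\).  Therefore \(\sigma_1=\sigma_2\) near the origin.
\end{proof}

\section{Proof of the main theorem}
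\label{sec:global}

We need a region in which the Green functions are known to agree.  It is
provided by the following result, proved in Appendix \ref{app:boundary}.

\begin{proposition}
\label{prop:boundary}
Under the hypotheses of Theorem \ref{thm:main}, every point of \(\Gamma\) has
\(H^{s+1}\) boundary charts in \(M_1\) and \(M_2\), agreeing on \(\Gamma\) and
with a common half-ball in \(\{x_n\ge0\}\) as range, such that the extension of
\(\sigma_2-\sigma_1\) by zero to the full ball belongs to \(H^s\).
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: A common cap.}
In the charts of Proposition \ref{prop:boundary}, extend \(\sigma_1\) across
\(x_n=0\) in \(H^s\), and use the same extension for \(\sigma_2\).  Attach to
both manifolds the cap \(\{-\psi(x')<x_n<0\}\), where \(\psi\ge0\) is a small
smooth function whose positivity set \(\Gamma_0\Subset\Gamma\) is a ball.  We
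obtain compact manifolds \(N_j\) with \(H^{s+1}\) atlases and \(H^s\) metrics.
Let \(G_j\) be their Dirichlet Green functions.

Fix a ball \(B\) compactly contained in the cap.  For \(f\in C_c^\infty(B)\),
let \(u_j^f\) solve \(-\Delta_{g_j}u=f\) on \(N_j\) with zero boundary values.
The trace of \(u_1^f\) on \(\partial M_1\) has compact support in \(\Gamma\).
Its harmonic extension to \(M_2\) has the same flux through \(\Gamma\), so it
can be glued to \(u_1^f\) on the cap.  Hence \(u_1^f=u_2^f\) on the cap.

Let \(I_j(x)\) be the functional \(f\mapsto u_j^f(x)\).  It is continuous in
\(x\) for each \(f\), vanishes on \(\partial N_j\), and is nonzero in the
interior by the maximum principle.  It separates interior points: if
\(I_j(x)=I_j(x')\), unique continuation gives \(G_j(x,\cdot)=G_j(x',\cdot)\),
and so \(x=x'\).  Similarly, suppose that a vector \(v\) at an interior point
\(x\) annihilates all \(du_j^f\).  Then \(v\cdot\nabla_xG_j(x,\cdot)\) vanishes
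off \(x\).  This integrable kernel represents \(v\cdot\nabla u(x)\) in terms of
\(\Delta u\), for every \(u\in C_c^2\), so \(v=0\).  Thus the functions
\(u_j^f\) provide harmonic coordinates at each interior point outside
\(\overline B\).

\emph{Step 2: The matched set.}
Consider the interior points of \(N_1\) near which there is a \(C^2\) local
isometry \(\Psi\) into the interior of \(N_2\) with \(I_2\circ\Psi=I_1\).  They
form an open set containing the cap.  Let \(\mathcal O\) be the component that
contains the cap.  By separation, \(\Psi\) is single valued and injective on
\(\mathcal O\).  The identity
\[
  G_1(x,y)=G_2(\Psi(x),\Psi(y))
\]
holds for \(x\in\mathcal O\) and \(y\in B\).  By unique continuation it holds
on \(\mathcal O\times\mathcal O\).

Suppose that \(\mathcal O\) is not the whole interior.  Then some coordinate
ball in \(\mathcal O\) has on its boundary an interior point
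\(x_1\notin\mathcal O\).  Any limit \(x_2\) of \(\Psi(x)\), as \(x\to x_1\),
satisfies \(I_2(x_2)=I_1(x_1)\).  Hence \(x_2\) is unique, interior, and not in
the cap.  Choose sources \(f_1,\dots,f_n\) such that the functions
\(u_1^{f_i}\) are coordinates near \(x_1\).  By continuity, the differentials
of the \(u_2^{f_i}\) at \(x_2\) have the same Gram matrix, so these functions
are coordinates near \(x_2\).

In these charts, \(\Psi\) is the identity on a set containing a ball tangent at
the image of \(x_1\).  Theorem \ref{thm:local} shows that the conductivities,
and hence the metrics, agree near that point.  By unique continuation, all the
functions \(u_1^f\) and \(u_2^f\) agree there too.  Thus \(x_1\in\mathcal O\),
a contradiction.

\emph{Step 3: The boundary.}
The image of \(\Psi\) is open.  It is also closed in the interior of \(N_2\),
because \(I_1(x)\) tends to zero when \(x\) approaches \(\partial N_1\).  Hence
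\(\Psi\) is an isometry between the interiors.  Since it is the identity on the
cap, it maps the interior of \(M_1\) onto that of \(M_2\).  It extends to an
isometry of the metric completions, which is a bi-Lipschitz map \(M_1\to M_2\)
fixing \(\Gamma_0\).  It is the identity in harmonic coordinates, so it belongs
to \(H^{s+1}_{\mathrm{loc}}\) for the original value of \(s\).

Finally, let \(v_j\) be the harmonic extensions of \(f\in C_c^\infty(\Gamma)\).
The functions \(v_1\) and \(v_2\circ\Psi\) have the same Cauchy data on
\(\Gamma_0\), so they are equal.  Thus \(f\circ\Psi=f\) on \(\partial M_1\) for
every such \(f\), and \(\Psi\) fixes all of \(\Gamma\).
\end{proof}

\appendix

\section{Details of the boundary determination}
\label{app:boundary}

The higher normal derivatives of an \(H^s\) metric exist only as \(L^2\)
traces.  We recover them almost everywhere by the method of singular solutions,
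using the following consequence of \cite[Theorem 1.1]{Alessandrini}.  Let
\(\sigma\) be symmetric, Lipschitz and uniformly elliptic in a ball centered at
\(z\).  Let \(V=P(\partial)\Phi\), where \(\Phi\) is the fundamental solution
for the constant matrix \(\sigma(z)\) and \(P\) is homogeneous of degree \(k\).
Then there is a solution of \(\diver(\sigma\nabla u)=0\) in the punctured ball
such that \(v=u-V(\cdot-z)\) satisfies
\begin{equation}
  |v(x)|+|x-z||\nabla v(x)|\le C|x-z|^{2-n-k+1/2}.
  \label{eq:singular}
\end{equation}
The constant depends only on \(P\), the radius, and the bounds for \(\sigma\).

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
\emph{Step 1: The charts.}
Choose \(f_1,\dots,f_n\in C_c^\infty(\Gamma)\) so that the first \(n-1\) are
boundary coordinates near the given point, while \(f_n\ge0\) is not identically
zero and vanishes near that point.  By Hopf's lemma, their harmonic extensions
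form boundary charts in both manifolds.  In these charts
\(\diver\sigma_i=0\).  The entries of \(\sigma_ie_n\) on \(\{x_n=0\}\) are, up
to sign, the fluxes of the coordinate functions, so they agree for \(i=1,2\).

Put \(S=\sigma_2-\sigma_1\).  Since \(s-1/2\) is not an integer, it suffices to
show that the traces \(S_j=\partial_n^jS|_{x_n=0}/j!\) vanish for
\(j<s-1/2\).  Assume that this is known for smaller indices.  Then
\(S_je_n=0\).  For \(j=0\) this was just proved, and for \(j\ge1\) it follows
from \(\diver S=0\).

\emph{Step 2: A Lebesgue point.}
We claim that, for almost every \(z'\),
\begin{equation}
  \int_{B((z',0),\varrho)\cap\{x_n>0\}}|S(x)-x_n^jS_j(z')|\,dx=o(\varrho^{n+j}).
  \label{eq:lebesgue}
\end{equation}
Locally, \(S\) is a \(C^{j,\alpha}\) function of \(x_n\) with values in
\(L^2\), for some \(\alpha>0\).  Hence the functions
\[
  \phi_k(x')=2^{k(j+1)}\int_0^{2^{-k}}|S(x',x_n)-x_n^jS_j(x')|\,dx_n
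\]
have summable \(L^2\) norms.  Their Hardy--Littlewood maximal functions
therefore tend to zero almost everywhere.  Together with the Lebesgue
differentiation theorem for \(S_j\), this proves \eqref{eq:lebesgue}.

\emph{Step 3: An integral identity.}
Fix such a point \(z'\), and extend each \(\sigma_i\) separately as a Lipschitz
matrix field across \(x_n=0\).  Let \(\Phi_i\) be the fundamental solution for
\(\sigma_i(z',0)\).  For an integer \(N>s\), define polynomials in the
tangential frequency by
\[
  P_1(\xi)=S_j(z')(\xi,\xi)\,|\xi|^{2N},\qquad P_2(\xi)=|\xi|^{2N},
\]
and let \(V_i\) be obtained from \(\Phi_i\) by the real tangential differential
operator with symbol \(P_i\).  Take the singular solutions
\eqref{eq:singular} for these operators, with pole at \((z',-t)\), \(t>0\).
Multiply them by a fixed cutoff equal to one near the pole, and correct the
error by solving a Dirichlet problem on \(M_i\) with zero boundary values.  The
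corrections are bounded in \(C^1\), uniformly in \(t\).  We obtain harmonic
functions \(u_i\) on \(M_i\) whose boundary values are supported in \(\Gamma\).

Let \(\chi\) be a cutoff in the chart, equal to one on the support of the first
cutoff.  Green's formula, together with the equality and symmetry of the DN
maps, gives
\[
  \int_{x_n>0}\chi\,S\nabla u_1\cdot\nabla u_2\,dx=O(1).
\]
Rescale by \(t\), multiply by \(t^{n+4N-j}\), and let \(t\to0\).  By
\eqref{eq:singular} and \eqref{eq:lebesgue}, applied on dyadic annuli, the
limit is
\begin{equation}
  \int_{x_n>0}x_n^j\,S_j(z')\nabla V_1(x+e_n)\cdot\nabla V_2(x+e_n)\,dx=0 .
  \label{eq:half-space}
\end{equation}

Write
\[
  \sigma_i(z',0)=\begin{pmatrix}A_i&v\\v^T&d\end{pmatrix},\qquad
  q_i(\xi)=\bigl(dA_i(\xi,\xi)-(v\cdot\xi)^2\bigr)^{1/2}.
\]
By Step 1, \(v\) and \(d\) do not depend on \(i\).  For \(x_n>0\), the
tangential Fourier transform of \(\Phi_i\) is
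\[
  \frac1{2q_i(\xi)}
  \exp\Bigl(-\frac{x_n}{d}\bigl(q_i(\xi)+\sqrt{-1}\,v\cdot\xi\bigr)\Bigr).
\]
Only tangential derivatives occur in \eqref{eq:half-space}, because
\(S_je_n=0\).  In Plancherel's formula the oscillating factors cancel, and we
obtain
\[
  \int_{\R^{n-1}}\bigl(S_j(z')(\xi,\xi)\bigr)^2\,
  \frac{|\xi|^{4N}e^{-(q_1+q_2)/d}}{q_1q_2(q_1+q_2)^{j+1}}\,d\xi=0 .
\]
Hence \(S_j(z')=0\), which completes the induction.
\end{proof}

\end{document}
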